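\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,url}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\Spec}{Spec}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main theorem}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Integral points and large fundamental groups]{Uniform and polylogarithmic bounds for integral points on varieties with large fundamental group}
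\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brunebarbe and Maculan showed that a variety with large \'etale fundamental group has $O(B^\epsilon)$ $S$-integral points of height at most $B$. We weaken their hypothesis and make the bound uniform in $S$ and in the number field, whose degree is unrestricted. When a finite cover has large pro-$\ell$ fundamental group, we prove a uniform polylogarithmic bound. These results are unconditional. For an arbitrary large fundamental group we obtain the optimal shape $(\log B)^{O(1)}$, taking as hypotheses the Bombieri--Lang statement, the existence of good minimal models, and virtual abelianity in Kodaira dimension zero.
\end{abstract}

\maketitle

\section{Introduction}

We first fix the counting function and recall what is known about it.

\subsection{Growth of integral points}

\subsubsection{Notation}
Fix a number field $K\subset\bbC$, a projective $K$-variety $X$, an absolute logarithmic height $h$ attached to an ample line bundle, and an open subset $U\subset X$. In a projective flat model of $X$ over $\cO_K$, remove the closure of $X\smallsetminus U$ and call the result $\cU$. For a finite extension $F/K$, a finite set $S$ of finite places of $F$, and $T\ge1$, put
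\begin{align*}
\nu(F,S;T)&:=\log^+\#\{x\in\cU(\cO_{F,S}) : h(x)\le T\},\\
\delta(F,S)&:=1+\frac{1}{[F:\bbQ]}\Big(\log|\disc F|+\sum_{v\in S}\log \mathrm{N}v\Big).
\end{align*}
In terms of $B=\exp T$, growth is subpolynomial when $\nu=o(T)$ and polylogarithmic when $\nu=O(\log T)$.

\subsubsection{Earlier work}
Ellenberg, Lawrence and Venkatesh \cite{ELV} combined \'etale covers with the determinant method \cite{BP,HB}. They proved $\nu(K,S;T)=o(T)$ when $U$ carries a geometric variation of Hodge structure with quasi-finite period map, and asked for a more precise bound. Brunebarbe and Maculan \cite{BM} reached the same conclusion for every normal $U$ with large \'etale fundamental group. This is the theorem we improve. For related results see \cite{Chiu1,Mem}. In all these statements the number field and $S$ are fixed.

The closest quantitative work is due to Chiu \cite{Chiu2}. He covers the points of bounded height on a smooth proper variety by polylogarithmically many proper subvarieties, given a tower of covers satisfying a height comparison and a cohomological bound. He verifies these conditions for abelian varieties.

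In another direction, McKinnon \cite{McK} derived subpolynomial bounds from Vojta's height inequality. That inequality concerns points of bounded degree, and its error term $\epsilon h$ does not separate $B^\epsilon$ from a power of $\log B$.

\subsection{Large fundamental groups}
We write $\pi_1$ for the \'etale fundamental group and $\pi_1^{(\ell)}$ for its maximal pro-$\ell$ quotient. Let $V$ be a normal integral variety over $\bar K$ and $\Gamma$ a quotient of $\pi_1(V)$. The \emph{monodromy} in $\Gamma$ of an integral subvariety $Y$ is the image of $\pi_1(Y^\reg)\to\Gamma$, taken up to conjugacy. Passing to a dense open subset of $Y$, or to its normalization, does not change it.

Following Koll\'ar \cite{Kol93}, $\Gamma$ is \emph{large} if all positive-dimensional subvarieties have infinite monodromy. The group $\pi_1(V)$ is \emph{generically large} if this holds for the subvarieties of $V_\bbC$ through a very general point. If $\pi_1(V)$ is large, every desingularization of a subvariety of $V$ has generically large fundamental group.

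\subsection{Main result}
The last part of the theorem refers to the following statements.
\begin{itemize}
\item[(L)] The rational points of a positive-dimensional variety of general type over a number field are not Zariski dense.
\item[(M)] A smooth complex projective variety that is not uniruled has a good minimal model.
\item[(F)] A smooth complex projective variety of Kodaira dimension zero has virtually abelian \'etale fundamental group.
\end{itemize}

\begin{maintheorem}
Suppose that $U$ is geometrically integral and normal, and that $\pi_1(U_{\bar K})$ is large. Write $\delta=\delta(F,S)$.
\begin{enumerate}
\item For each $\epsilon>0$ there is a constant $C$ such that, for all $F$, $S$ and $T\ge1$,
\[ \nu(F,S;T)\le [F:\bbQ]\,(\epsilon T+C\delta). \]
Here it is enough that every positive-dimensional subvariety of $U_{\bar K}$ have a desingularization with generically large fundamental group.
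\item Suppose that $\pi_1^{(\ell)}(U')$ is large for some prime $\ell$ and some connected finite \'etale cover $U'\to U_{\bar K}$. Then there is a constant $C$ such that, for all $F$, $S$ and $T\ge1$,
\[ \nu(F,S;T)\le C\,[F:\bbQ]\,\delta\,\log(2+T/\delta). \]
\item Assume \textup{(L)}, \textup{(M)} and \textup{(F)}. Then, with no further condition on the fundamental group, for each $S$ there is a constant $C$ such that
\[ \nu(K,S;T)\le C\log(2+T). \]
\end{enumerate}
\end{maintheorem}

For $F=K$ and fixed $S$, part (1) gives the theorem of \cite{BM}. The hypothesis of (2) does not ask for a linear representation, but it holds whenever $U(\bbC)$ carries a large local system over any field (Lemma \ref{lem:linear}).

Parts (1) and (2) also bound rational points in terms of their conductor. Indeed, at most $\zeta_F(2)\exp(2[F:\bbQ]\Delta)\le\exp(3[F:\bbQ]\Delta)$ sets $S$ satisfy $\delta(F,S)\le\Delta$. So both bounds hold, with $\Delta$ in place of $\delta$, for the points of $U(F)$ that are $S$-integral for at least one such $S$.

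The case $U=\mathbb{G}_m$ shows that the logarithm in (2) and (3) cannot be improved. Units in an infinite class field tower show that the factor $[F:\bbQ]$ is needed. When $F=\bbQ$ and $S$ is an initial segment of the primes, the coefficient of $\log T$ in (2) is within a factor $O(\log\delta)$ of the true one.

\subsubsection*{What is conditional}
Parts (1) and (2) are unconditional. The statement one would most like is (3), and we do not prove it without its three hypotheses. Statement (L) follows from Vojta's height inequality, a proof of which was announced by OpenAI in 2026; see its use in \cite[Appendix A]{Manin}. To our knowledge, (M) and Campana's abelianity conjecture, which contains (F), are announced in the collection \cite{OAI}. We have not verified these texts, and we therefore keep the three statements as hypotheses. In dimension at most three, (M) is classical and (F) is proved in \cite{NS}, so only (L) is needed there.

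\subsubsection*{The two ingredients}
The arithmetic ingredient is a determinant method for covers of affine space. It depends polynomially on the degree, and it involves neither an embedding of the cover nor its height.

\begin{theoremintro}\label{thm:A}
For each $m\ge1$ there is a constant $c=c(m)$ with the following property. Let $F$ be a number field, $T\ge1$ and $\Theta\ge2$. Let $g\in F[t_1,\dots,t_m]$ be non-zero, of degree $\le\Theta$ and height $\le\Theta T$. Let $\pi\colon W\to\bbA^m_F\smallsetminus\{g=0\}$ be a connected finite \'etale cover of degree $q\le\Theta$. Then the points of $\pi(W(F))$ of height $\le T$ lie on at most
\[ \exp\big(c\,[F:\bbQ]\,(Tq^{-1/m}+\log \Theta T)\big) \]
hypersurfaces defined over $F$, each of degree $\le\Theta^c$.
\end{theoremintro}

The proof uses interpolation determinants with multiplicities \cite{Lau}, and it removes the multiplicities as in the Schneider--Lang--Bombieri method \cite{Wal}. It is applied within the descending induction on dimension of \cite{ELV,BM}.

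The geometric ingredient is used only for (3). It shows that non-linear groups do not occur on the subvarieties that carry the points.

\begin{theoremintro}\label{thm:B}
Assume \textup{(M)} and \textup{(F)} in dimension $\le n$. Let $V$ be a smooth integral variety of dimension $n$ over $\bar K$. Suppose that no connected finite \'etale cover of $V$ admits a dominant rational map to a positive-dimensional variety of general type. Then the image of $\pi_1^{\mathrm{top}}(V(\bbC))$ in $\pi_1(V)$ is virtually solvable and linear over $\bbQ$.
\end{theoremintro}

Alternating rational and Iitaka quotients is an idea of Campana \cite{Cam}. Bounding fundamental groups through the Jordan property goes back at least to \cite{BFMS}.

\subsubsection*{Organization of the paper}
Section 2 contains the geometry, including Theorem \ref{thm:B}. Section 3 proves Theorem \ref{thm:A} and counts twists. Section 4 assembles the proof of the Main theorem.

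\subsubsection*{Conventions}
Absolute values on a number field $F$ extend the usual ones on $\bbQ$, and $n_v=[F_v:\bbQ_v]/[F:\bbQ]$. For $a\in F^m$ we put $\|a\|_v=\max\{1,|a_1|_v,\dots,|a_m|_v\}$ and $h(a)=\sum n_v\log\|a\|_v$. For a polynomial $g$, the largest absolute value of a coefficient is $|g|_v$, and $h(g)=\sum n_v\log|g|_v$. The degree of an affine variety is that of its projective closure. The root discriminant of $F$ is $\rd F$, and $G_F$ is its absolute Galois group.

\section{Geometry}

\subsection{Finite quotients and pro-$\ell$ quotients}

\begin{lemma}\label{lem:covers}
Let $V$ be a smooth geometrically integral $K$-variety with $\pi_1(V_{\bar K})$ generically large. Let $V^0$ be a dense affine open subset, embedded as a closed subvariety of $\bbA^N$. Given $D,d\ge1$, there are a proper closed subset $Z\subset V^0$ and a continuous homomorphism $\rho\colon\pi_1(V)\to G$ to a finite group such that
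\[ \#\rho(\pi_1(Y^\reg))\ge d \]
for every positive-dimensional integral closed $Y\subset V^0_{\bar K}$ of degree $\le D$ not contained in $Z_{\bar K}$.
\end{lemma}

\begin{proof}
This is the argument of \cite[Proposition 2.9]{BM}, which follows \cite[Proposition 2.4]{Kol93}. The integral closed subvarieties of $V^0_\bbC$ of degree $\le D$ form finitely many algebraic families. After stratifying the parameter spaces, their smooth loci form topological fibre bundles. The monodromy is then constant, up to conjugacy, in each family.

A family of positive-dimensional subvarieties with finite monodromy sweeps out a constructible set containing no very general point. Such a set is not dense. The $\bar K$-points of these finitely many sets therefore lie in a proper closed subset $Z$ defined over $K$.

For each remaining family choose $d$ distinct elements of its monodromy group. Since $\pi_1(V_{\bar K})$ is a subgroup of the profinite group $\pi_1(V)$, some finite quotient of $\pi_1(V)$ keeps these elements distinct.
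\end{proof}

\begin{lemma}\label{lem:linear}
Let $V$ be a normal integral variety over $\bar K$, and $M$ a quotient of $\pi_1^{\mathrm{top}}(V(\bbC))$ that is linear over some field. There are a prime $\ell$ and a connected finite \'etale cover $V'\to V$ with the following property. A subvariety of $V'$ has infinite monodromy in $\pi_1^{(\ell)}(V')$ whenever its image in $V$ has infinite topological monodromy in $M$.
\end{lemma}

\begin{proof}
Being finitely generated and linear, $M$ has a subgroup $M'$ of finite index that is residually a finite $\ell$-group for some $\ell$ \cite[Theorem 4.7]{Weh}. Let $V'$ be the corresponding cover. Then $M'$ embeds in its pro-$\ell$ completion, which is a quotient of $\pi_1^{(\ell)}(V')$. The subvarieties in question have infinite monodromy in $M'$.
\end{proof}

\subsection{Two kinds of towers}
Let $\Phi_0$ be an integral variety over an algebraically closed field of characteristic $0$. A \emph{tower} over $\Phi_0$ is an increasing sequence of finite Galois extensions of its function field, all \'etale over one smooth dense open subset. We write $\Phi_j$ for smooth projective models of these fields. The \emph{group} of the tower is the inverse limit of the Galois groups. It is topologically finitely generated.

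\begin{lemma}\label{lem:towers}
The group $\Gamma$ of a tower of complex varieties is virtually abelian in each of the following cases:
\begin{enumerate}
\item[(a)] all the $\Phi_j$ are rationally connected;
\item[(b)] all the $\Phi_j$ have Kodaira dimension zero, and \textup{(M)} and \textup{(F)} hold in dimension $\dim\Phi_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Prokhorov--Shramov \cite{PS} and Birkar \cite{Bir}, a finite group of birational automorphisms of a rationally connected variety has a normal abelian subgroup of index $\le J$, where $J$ depends only on the dimension. The group $\Gamma$ has finitely many open subgroups of index $\le J$. Their intersection is open and has abelian image at every level of the tower. Hence it is abelian.

(b) By (M), each $\Phi_j$ has a terminal projective model $\Psi_j$ with $K_{\Psi_j}\sim_\bbQ0$. Let $\omega$ be a nowhere vanishing $r$-canonical form on $\Psi_0$. Its pull-back to $\Phi_j$ is regular, so its divisor on $\Psi_j$ is effective, hence zero.

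For a divisorial valuation $w$ of $\bbC(\Psi_j)$ put $a(w)=1+w(\omega)/r$. Since $\Psi_j$ is terminal, $a(w)\ge1$, with equality exactly when $w$ is a prime divisor of $\Psi_j$. If $w$ lies over the valuation $w_0$ of $\bbC(\Psi_0)$ with ramification index $e$, then $a(w)=e\,a(w_0)$. Thus a prime divisor of $\Psi_j$ lies over a prime divisor of $\Psi_0$ and is unramified over it.

Only finitely many prime divisors of $\Psi_0$ ramify somewhere in the tower. Choose $j$ so that all of them ramify at level $j$. As the extensions are Galois, no prime divisor of $\Psi_j$ lies over one of them. The tower above level $j$ is therefore unramified in codimension one on $\Psi_j$. By purity, an open subgroup of $\Gamma$ is a quotient of $\pi_1(\Psi_j^\reg)$.

By \cite[Theorem 1.5]{GKP}, there is a finite cover $\Psi'\to\Psi_j$, \'etale in codimension one, with $\pi_1(\Psi'^{\,\reg})=\pi_1(\Psi')$. The variety $\Psi'$ is terminal with $K_{\Psi'}\sim_\bbQ0$. A desingularization of $\Psi'$ has Kodaira dimension zero, and its fundamental group surjects onto $\pi_1(\Psi')$. By (F), the group $\pi_1(\Psi'^{\,\reg})$ is virtually abelian. It has finite index in $\pi_1(\Psi_j^\reg)$, which proves the claim.
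\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
A profinite group has \emph{finite rank} if its closed subgroups are topologically generated by a bounded number of elements. This property is stable under extensions and under passing to overgroups of finite index. It holds for topologically finitely generated virtually abelian groups.

We prove the following by induction on the dimension, the case of a point being trivial.

\smallskip
\emph{Let $(X_j)$ be a tower over $\bar K$ of dimension $\le n$. If no $X_j$ dominates a positive-dimensional variety of general type, then its group $\Gamma$ has finite rank.}
\smallskip

Let $E_j$ be the function field of $X_j$. We may discard finitely many levels. Since a variety dominated by a uniruled variety of the same dimension is uniruled, we may assume that either all the $X_j$ are uniruled or none is.

In the first case let $B_j\subset E_j$ be the function field of the maximal rationally connected quotient. In the second case (M) gives $\kappa(X_j)\ge0$, and we let $B_j$ be the function field of the base of the Iitaka fibration. In both cases $B_j$ is algebraically closed in $E_j$. Its transcendence degree is less than $\dim X_j$; in the second case this is because $X_j$ is not of general type.

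We have $B_j\subset B_{j+1}$, by functoriality of the rational quotient \cite[IV.5.5]{Kol96} or by pulling back pluricanonical forms. After discarding more levels, the transcendence degree of $B_j$ is constant. Then $B_j$ is the algebraic closure of $B_0$ in $E_j$, it is Galois over $B_0$, and there is an exact sequence
\[ 1\longrightarrow\Gal(E_j/E_0B_j)\longrightarrow\Gal(E_j/E_0)\longrightarrow\Gal(B_j/B_0)\longrightarrow1. \]
In the limit we obtain $1\to\Gamma'\to\Gamma\to\Gamma''\to1$.

The fields $B_j$ form a tower. To see this, choose a smooth surjection between smooth models of $E_0$ and $B_0$, with all the $E_j$ \'etale over the source. The normalization of the target in $B_j$ becomes \'etale after this base change, so it is \'etale. The varieties of this tower are dominated by the $X_j$. By induction, $\Gamma''$ has finite rank.

The group $\Gamma'$ is the group of the tower of geometric generic fibres, with function fields $E_j\otimes_{B_j}\bar B_0$. These fibres are all rationally connected, or all of Kodaira dimension zero. After embedding $\bar B_0$ in $\bbC$, Lemma \ref{lem:towers} shows that $\Gamma'$ is virtually abelian. Hence $\Gamma$ has finite rank, and the induction is complete.

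Apply this to a cofinal tower of \'etale Galois covers of $V$. The image $M$ of $\pi_1^{\mathrm{top}}(V(\bbC))$ in $\pi_1(V)$ is finitely generated and residually finite, and its finite quotients have bounded rank. By the theorem of Mann and Segal \cite{MS}, such a group is virtually solvable of finite rank. A finitely generated residually finite group of this kind is linear over $\bbQ$; see \cite[Chapter 5]{LS}. \qed

\section{Arithmetic}

In this section $F$ is a number field of degree $f$.

\subsection{Taylor coefficients}
We keep the notation of Theorem \ref{thm:A}. Let $R$ be the integral closure of $F[t]$ in $F(W)$. Put $\theta_v=1/(2q)$ if $v$ lies over a prime $p\le q$, and $\theta_v=1$ at all other places.

We use the following theorem of Dwork, Robba, Schmidt and van der Poorten, in the form given in \cite[\S4]{BB}. Let $P(s,Z)\in\bbC_p[s,Z]$ be monic of degree $\le q$ in $Z$, and suppose its discriminant has no zero in $|s|<r$. Then every root of $P$ in $\bbC_p[[s]]$ converges for $|s|<r$ if $p>q$, and for $|s|<r/(2q)$ in any case.

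\begin{lemma}\label{lem:taylor}
Suppose that $g$ has no zero in the polydisc $\mathbb{D}=\{|t-a|_v<\varrho\}\subset\bbC_v^m$. Let $\varphi\in R$ satisfy $|\varphi|_v\le M$ on $\pi^{-1}(\mathbb{D})$. Then, at any point above $a$, the coefficient of $(t-a)^\alpha$ in the expansion of $\varphi$ has absolute value at most $M(\theta_v\varrho)^{-|\alpha|}$. In particular, if $\theta_v=1$, the cover splits into $q$ sheets over $\mathbb{D}$.
\end{lemma}

\begin{proof}
For Archimedean $v$ this is Cauchy's inequality, so let $v$ be finite. Let $P(t,Z)$ be the minimal polynomial of $\varphi$. Choose $u\in\bbC_v^m$ of norm $1$ such that the discriminant of $P$ does not vanish identically on the line $t=a+su$. Differentiation in the direction $u$ lifts to a derivation $\partial$ of $W$, and $\varphi_j=\partial^j\varphi/j!$ is regular on $W$.

Fix $r<\varrho$ in $|\bbC_v^\times|_v$. For $\tau$ on the circle $|\tau|_v=r$, outside finitely many open discs of radius $r$, the discriminant has no zero in $|s-\tau|_v<r$. Every branch of $\varphi$ at $\tau$ then converges for $|s-\tau|_v<\theta_vr$ and is bounded there by $M$. Hence $|\varphi_j|_v\le M(\theta_vr)^{-j}$ at all points above such a $\tau$.

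The coefficients of the characteristic polynomial of $\varphi_j$ are rational functions of $s$ without poles in $|s|_v\le r$. Each attains its maximum on this disc at one of the points $\tau$ above. So the same bound for $\varphi_j$ holds above $s=0$. Now let $r\to\varrho$.

The value of $\varphi_j$ at a point above $a$ is the value at $u$ of the homogeneous part of degree $j$ of the expansion. The Gauss norm of this part is attained at some admissible $u$, which proves the estimate. When $\theta_v=1$, the expansions at the $q$ points above $a$ converge on $\mathbb{D}$ and give the sheets.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
The constants $c_i$ depend only on $m$. Let $\Sigma$ be the finite set of $w\in W(F)$ whose image $a=\pi(w)$ has height $\le T$.

\subsubsection{Radii}
For $w\in\Sigma$, the polynomial $g_w(s)=g(a+s)/g(a)$ has constant term $1$ and height $O_m(\Theta T)$. Thus
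\begin{equation}\label{eq:bad}
\sum_v n_v\log(\|a\|_v|g_w|_v)\le c_1\Theta T,
\end{equation}
and all terms of the sum are non-negative. Put $\varrho_v(w)=1/|g_w|_v$ for finite $v$ and $\varrho_v(w)=1/(4m|g_w|_v)$ for infinite $v$. Then $g$ has no zero in the open polydisc of radius $\varrho_v(w)$ about $a$, and
\begin{equation}\label{eq:radii}
\sum_v n_v\log\frac1{\theta_v\varrho_v(w)}\le c_2\Theta^2T.
\end{equation}

\subsubsection{Classes of points}
Call a place $v\mid p$ \emph{good} for $w$ if $\|a\|_v|g_w|_v\le p$. By \eqref{eq:bad}, there are at most $3c_1\Theta T$ primes above which the good places have total weight $\sum n_v<1/2$. So we may attach to $w$ a prime $p$ with $q<p\le(\Theta T)^{c_3}$ such that the set $I$ of good places above $p$ has weight at least $1/2$. Let $b\ge1$ be the least integer with
\[ Q:=b\log p\ge12\,Tq^{-1/m}. \]
Then $Q\le12\,Tq^{-1/m}+\log p$.

For $v\in I$ we have $a\in p^{-1}\cO_v^m$. By Lemma \ref{lem:taylor}, the cover splits over the polydisc $|t-a|_v<1/p$. This polydisc depends only on $a$ modulo $p^{b+1}$.

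Partition $\Sigma$ according to the prime $p$, the set $I$, and, for each $v\in I$, the class of $a$ modulo $p^{b+1}\cO_v$ and the sheet containing $w$. For a given $p$ there are at most $(2q\,p^{(b+2)m})^f$ classes. So the total number of classes satisfies the bound in the theorem. It remains to find one hypersurface for each class.

\subsubsection{The determinant}
Fix a class $\{w_j\}$, with images $a_j$. Choose $z\in R$ generating $F(W)$ over $F(t)$. Let $V_k$ be the $F$-vector space with basis
\[ t^\beta z^i,\qquad |\beta|\le k,\quad 0\le i<q. \]
Its dimension is $r_k=q\binom{k+m}{m}$. We let $k\to\infty$ with all other data fixed. The error terms below may depend on these data, and in particular on $z$.

Let $\mu$ be the largest integer such that some non-zero element of $V_k$ vanishes to order $\ge\mu$ at every $w_j$. The Taylor coefficients of order $\le\mu$ at the $w_j$ span the dual of $V_k$. Choose $r_k$ independent ones, indexed by pairs $(j,\alpha)$, and evaluate them on the basis. This gives a determinant $\Lambda\in F^\times$, with rows $(j,\alpha)$.

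Let $M_v\ge1$ bound $|z^i|_v$, for $i<q$, above all the polydiscs of radius $\varrho_v(w_j)$. Since $z$ is integral over $F[t]$, we may take $M_v=1$ for almost all $v$. For finite $v$, Lemma \ref{lem:taylor} gives
\begin{equation}\label{eq:trivial}
\log|\Lambda|_v\le\sum_{(j,\alpha)}\Big(\log M_v+k\log\|a_j\|_v+\mu\log\frac1{\theta_v\varrho_v(w_j)}\Big).
\end{equation}
For infinite $v$ the same holds after adding $r_k(k\log2+\log r_k)$.

At $v\in I$ we do better. On the common sheet, expand the basis elements in the variable $\sigma=(t-a_1)/p$. By Lemma \ref{lem:taylor} their coefficients are bounded by $M_v\|a_1\|_v^k$, and $\|a_1\|_v=\|a_j\|_v$ for all $j$. The points $\sigma_j=(a_j-a_1)/p$ have norm $\le p^{-b}$. The functional $(j,\alpha)$ sends $\sigma^\gamma$ to $\binom\gamma\alpha\sigma_j^{\gamma-\alpha}p^{-|\alpha|}$, whose absolute value is at most $\exp(2Q\mu-Q|\gamma|)$. The Cauchy--Binet formula yields
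\begin{equation}\label{eq:gain}
\log|\Lambda|_v\le\sum_{(j,\alpha)}\big(\log M_v+k\log\|a_j\|_v+2Q\mu\big)-Q\,\Xi_k.
\end{equation}
Here $\Xi_k$ is the least possible sum of $|\gamma|$ over $r_k$ distinct multi-indices, so
\[ \Xi_k=\Big(\frac m{m+1}+o(1)\Big)q^{1/m}k\,r_k. \]

Insert \eqref{eq:gain} for $v\in I$ and \eqref{eq:trivial} for $v\notin I$ into the product formula. Using \eqref{eq:radii} and dividing by $r_k$, we find
\[ \big(\tfrac14-o(1)\big)Q\,q^{1/m}k\le k(T+\log2)+\mu\,(c_2\Theta^2T+2Q)+O(\log k). \]
The left side is at least $(3-o(1))Tk$, and $Q=O_m(\Theta T)$. Therefore $\mu\ge k/(c_4\Theta^2)$ for large $k$.

\subsubsection{Removing multiplicities}
Take a non-zero $\varphi\in V_k$ vanishing to order $\ge\mu$ at all the $w_j$. Its norm to $F[t]$ is a non-zero polynomial of degree $\le qk+O(1)$. It vanishes to order $\ge\mu$ at every $a_j$.

We now apply the inequality of Waldschmidt and Skoda (\cite[\S7.5]{Wal}; see also \cite{ELS}). It states that if a non-zero polynomial of degree $A$ vanishes to order $\ge\mu$ on a finite subset of $\bbC^m$, then this subset lies on a hypersurface of degree $\le mA/\mu$.

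For large $k$ we obtain a hypersurface of degree $\le2mc_4q\Theta^2\le\Theta^c$ through the $a_j$. By linear algebra it may be taken over $F$. \qed

\subsection{Lowering the dimension}

\begin{proposition}\label{prop:step}
For each $N$ there is a constant $c=c(N)\ge1$ with the following property. Let $Y\subset\bbA^N_F$ be an integral closed subvariety of dimension $m\ge1$ and degree $\le D$, with $D\ge2$. Let $\Sigma\subset Y(F)$ consist of points of height $\le T$, with $T\ge1$. Suppose there are at most $J$ connected finite \'etale covers of $Y^\reg$, all of degree $d$, such that each point of $\Sigma\cap Y^\reg$ lifts to an $F$-point of one of them. Here $J,d\ge1$. Then $\Sigma$ lies in at most
\[ J\exp\big(cf\,(Td^{-1/m}+\log dDT)\big) \]
integral closed subvarieties of $Y$ of dimension $m-1$ and degree $\le(dD)^c$.
\end{proposition}

\begin{proof}
Implied constants depend only on $N$. By B\'ezout's theorem, it suffices to cover $\Sigma$ by the stated number of hypersurfaces of degree $(dD)^{O(1)}$ not containing $Y$.

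The Chow form of the part at infinity of $Y$ has degree $\le D$ in each group of variables. So there are linear forms $t=(t_1,\dots,t_m)$, with integer coefficients in $[0,D]$, such that $t\colon Y\to\bbA^m$ is finite. Its degree is at most $D$. Some linear form $u$ with integer coefficients in $[0,D^2]$ separates the points of the geometric generic fibre, and hence generates $F(Y)$ over $F(t)$. Let $P(t,u)$ be its minimal polynomial, which has total degree $\le D$. The points of $(t,u)(\Sigma)$ have height $\le T':=T+O(\log D)$.

Consider the polynomials in $(t,u)$ of degree $\le\deg P$ that vanish on $(t,u)(\Sigma)$. If one of them is not proportional to $P$, it does not vanish on $Y$, and we are done. Otherwise Cramer's rule gives $h(P)\le D^{O(1)}T$. The discriminant $g(t)$ of $P$ then has degree $D^{O(1)}$ and height $\le D^{O(1)}T$.

The ring $F[t,u,1/g]$ is \'etale over $F[t,1/g]$. It is therefore normal and equal to $\cO(Y)[1/g]$. Over $\{g\ne0\}$, each of the given covers becomes a connected finite \'etale cover of degree between $d$ and $dD$. Apply Theorem \ref{thm:A} to each, with height bound $T'$ and $\Theta=(dD)^{O(1)}$. Pull the resulting hypersurfaces back by $t$, and add the hypersurface $g(t)=0$.
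\end{proof}

If $Y$ is not geometrically integral, then $Y^\reg(F)$ is empty. In that case the proposition applies with $J=1$ and any $d$.

\subsection{Twists}
The next lemma is a form of Hermite's theorem that is uniform in the base field; compare \cite{Sch}.

\begin{lemma}\label{lem:hermite}
For a finite group $G$ there is a constant $C=C(G)$ such that, for all $F$ and $S$, at most $\exp(Cf\delta(F,S))$ continuous homomorphisms $G_F\to G$ are unramified at the finite places outside $S$. The field $E$ cut out by any of them satisfies $\log\rd E\le\delta(F,S)+\log\#G$.
\end{lemma}

\begin{proof}
Put $k=[E:F]$. At a place $w$ of $E$ with ramification index $e$, the exponent of the relative different is at most $e-1+w(e)$, and $e$ divides $k$. Summing over $w$ gives the bound on $\rd E$.

Suppose $k\ge2$, and let $A=13\rd E$. By Minkowski's theorem in its counting form, at least $(A/\sqrt{\rd E})^{kf}$ integers of $E$ have all their conjugates bounded by $A$. On the other hand, distinct algebraic integers are at distance $\ge1$ in the sup norm over all embeddings. So a number field of degree $n'$ contains at most $(3A)^{n'}$ such integers.

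There are at most $2^k$ proper subfields of $E$ containing $F$, each of degree $\le kf/2$. Since $(A/\sqrt{\rd E})^{kf}>2^k(3A)^{kf/2}$, one of these integers generates $E$ over $F$.

Its minimal polynomial has $k$ non-leading coefficients in $\cO_F$, with conjugates bounded by $(2A)^k$. As $\log A=O_G(\delta(F,S))$, there are at most $\exp(O_G(f\delta(F,S)))$ such polynomials. Each field $E$ accounts for boundedly many homomorphisms.
\end{proof}

Let $Y$ be a smooth geometrically integral $F$-variety. For each $x\in Y(F)$ choose a corresponding section $s_x\colon G_F\to\pi_1(Y)$.

\begin{lemma}\label{lem:lift}
Let $\rho$ be a continuous homomorphism from $\pi_1(Y)$ to a profinite group, and suppose that $\rho(\pi_1(Y_{\bar F}))$ has finite order $d$. The points $x$ with a given value of $\rho\circ s_x$ all lift to $F$-points of one connected finite \'etale cover of degree $d$.
\end{lemma}

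\begin{proof}
Let $\sigma$ be this value, and write $\bar\gamma$ for the image of $\gamma\in\pi_1(Y)$ in $G_F$. The closed subgroup $\{\gamma:\rho(\gamma)=\sigma(\bar\gamma)\}$ contains $s_x(G_F)$ for each of these $x$. It meets $\pi_1(Y_{\bar F})$ in the kernel of the restriction of $\rho$. Hence it has index $d$ and defines the required cover.
\end{proof}

\section{Proof of the main theorem}

\subsection{Setup}
Write $f=[F:\bbQ]$ and $\delta=\delta(F,S)$. Constants $C$ may change from line to line, but never depend on $F$, $S$ or $T$ in the proofs of (1) and (2).

We prove each assertion for the points lying on an arbitrary closed subvariety $U_1\subset U$, by induction on $n=\dim U_1$. The case $n=0$ is clear. We may freely perform the following operations:
\begin{itemize}
\item add to $S$ the places above a fixed finite set of primes;
\item replace $K$ by a fixed finite extension $K'$, and $F$ by $FK'$;
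\item multiply $T$ by a fixed constant.
\end{itemize}
Each multiplies $f$, $\delta$ and $T$ by at most a constant. This is harmless in (2), because $\delta\log(2+T/\delta)$ is homogeneous and increasing in both variables. In (1), the first operation affects only $C$. The other two will be performed before $\epsilon$ is chosen for $U_1$, so it suffices to rescale $\epsilon$.

We may thus assume $U_1$ geometrically integral. Let $V\to U_1$ be a projective desingularization. Choose a dense affine open subset $V^0\subset V$ that maps isomorphically onto its image, and a closed embedding $V^0\subset\bbA^N$. After inverting finitely many primes, $V\to U$ extends to a proper morphism $\cV\to\cU$.

A point $x\in\cU(\cO_{F,S})$ lying in the image of $V^0$ lifts to $\cV(\cO_{F,S})$, and its height in $\bbA^N$ is at most $C\max\{1,h(x)\}$. By induction, it suffices to bound the cardinality of
\[ \Sigma:=\{x\in V^0(F)\cap\cV(\cO_{F,S}) : x\text{ has height}\le T\text{ in }\bbA^N\}. \]
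In (1) we may also discard a proper closed subset of $V^0$ depending on $\epsilon$. Let $c=c(N)$ be the constant of Proposition \ref{prop:step}, and put $D_n=\max\{2,\deg V^0\}$.

\subsection{Proof of (1)}
The group $\pi_1(V_{\bar K})$ is generically large. For $m=n,\dots,1$ in turn, apply Lemma \ref{lem:covers} with $D=D_m$ and $d=d_m:=\lceil(cn/\epsilon)^m\rceil$. This gives $Z_m$ and $\rho_m\colon\pi_1(V)\to G_m$, and we put
\[ D_{m-1}=(d_m\,\#G_m\,D_m)^c. \]
These data do not depend on $F$, $S$ or $T$. Discard the union of the $Z_m$. After inverting finitely many primes, each $\rho_m$ factors through $\pi_1(\cV)$.

Let $Y\subset V^0_F$ be an integral closed subvariety of dimension $m$ and degree $\le D_m$ meeting $\Sigma$. If $Y$ is geometrically integral, its geometric monodromy in $G_m$ has order between $d_m$ and $\#G_m$. For $x\in\Sigma\cap Y^\reg$, the homomorphism $\rho_m\circ s_x$ is unramified outside $S$. By Lemmas \ref{lem:hermite} and \ref{lem:lift}, Proposition \ref{prop:step} applies with $J\le\exp(Cf\delta)$. If $Y$ is not geometrically integral, it applies with $J=1$ and $d=d_m$.

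In either case $\Sigma\cap Y$ lies in at most
\[ \exp\big(f\,(\epsilon T/n+C\delta+c\log T)\big) \]
integral subvarieties of dimension $m-1$ and degree $\le D_{m-1}$. Starting from $V^0_F$ and descending to dimension zero, we get
\[ \log^+\#\Sigma\le f\,(\epsilon T+C\delta+cn\log T). \]
Since $cn\log T\le\epsilon T+C$ and $\epsilon$ is arbitrary, this proves (1).

\subsection{Proof of (2)}\label{sec:two}
The argument uses only the following property of $V$ and $V^0$.
\begin{itemize}
\item[$(*)$] There is a connected finite \'etale cover $V'\to V_{\bar K}$ such that every positive-dimensional subvariety of $V'$ lying over $V^0$ has infinite monodromy in $\pi_1^{(\ell)}(V')$.
\end{itemize}
Under the hypothesis of (2), take for $V'$ a component of the pull-back of $U'$. The subvarieties in $(*)$ map quasi-finitely to $U'$, so their monodromy is infinite even in $\pi_1^{(\ell)}(U')$.

\subsubsection{Reduction to $V'=V$}
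After enlarging $K$ and inverting primes, $V'\to V$ extends to a finite \'etale cover of $\cV$. The fibre over $x\in\Sigma$ defines a homomorphism from $G_F$ to a fixed symmetric group, unramified outside $S$.

By Lemma \ref{lem:hermite}, every $x\in\Sigma$ lifts to an integral point of $V'$ over one of at most $\exp(Cf\delta)$ fields $E$. Each has degree $\le Cf$ and satisfies $\delta(E,S_E)\le C\delta$, where $S_E$ is the set of places above $S$. The preimage of $V^0$ is affine and finite over $V^0$, so the lifts have height $\le CT$ in any fixed affine embedding. We may therefore assume $V'=V$.

\subsubsection{A pro-$\ell$ representation}
Put $\Gamma=\pi_1^{(\ell)}(V_{\bar K})$. After enlarging $K$ and inverting finitely many primes, including $\ell$, we may assume the following. The base is an open subset $\mathcal B\subset\Spec\cO_K$, the scheme $\cV\to\mathcal B$ has a section, and it is the complement of a relative normal crossings divisor in a smooth projective $\mathcal B$-scheme.

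By \cite[Exp.~XIII, 4.3 and 4.4]{SGA1}, there is a continuous homomorphism $\pi_1(\cV)\to\Gamma\rtimes\pi_1(\mathcal B)$ inducing the natural map $\pi_1(V_{\bar K})\to\Gamma$. Since $\Gamma$ is topologically finitely generated, $\Aut\Gamma$ is virtually pro-$\ell$ \cite[Theorem 5.6]{DDMS}. After one more extension of $K$, the image $A$ of $\pi_1(\mathcal B)$ in $\Aut\Gamma$ is pro-$\ell$. We obtain a homomorphism to a pro-$\ell$ group,
\[ \rho\colon\pi_1(\cV)\longrightarrow\Gamma\rtimes A. \]

For $x\in\Sigma$, the homomorphism $\rho\circ s_x$ factors through $\mathcal G=\pi_1^{(\ell)}(\Spec\cO_{F,S})$. Apply Lemma \ref{lem:hermite} to $G=\bbZ/\ell\bbZ$. Together with Burnside's basis theorem, it shows that $\mathcal G$ is topologically generated by $r\le Cf\delta$ elements.

\subsubsection{A cover for each subvariety}
Put $\lambda=2+T/\delta$, and let $d$ be the least power of $\ell$ with $d\ge\lambda^n$. Let $Y\subset V^0_F$ be a geometrically integral closed subvariety of dimension $m\ge1$. Set
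\[ \Pi=\rho(\pi_1(Y^\reg)),\qquad H=\rho(\pi_1(Y^\reg_{\bar K})). \]
By $(*)$, $H$ is an infinite closed normal subgroup of the pro-$\ell$ group $\Pi$.

Choose a finite quotient of $\Pi$ in which the image of $H$ has order $\ge d$. A normal subgroup of a finite $\ell$-group is filtered by subgroups normal in the whole group, with successive quotients of order $\ell$. Hence there is a closed subgroup $H'\subset H$, normal in $\Pi$, with $[H:H']=d$.

For $x\in\Sigma\cap Y^\reg$, consider the homomorphism $\mathcal G\to\Pi/H'$ induced by $\rho\circ s_x$. Its composite with $\Pi/H'\to\Pi/H$ does not depend on $x$, because $\pi_1(Y^\reg)\to\Pi/H$ factors through $G_F$. So each generator of $\mathcal G$ has at most $d$ possible images, and at most $d^r$ homomorphisms occur.

By Lemma \ref{lem:lift}, Proposition \ref{prop:step} applies to $\Sigma\cap Y$ with this $d$ and with
\[ J=d^r\le\exp(Cf\delta\log\lambda). \]
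As before, it also applies when $Y$ is not geometrically integral.

\subsubsection{Conclusion}
Put $D_{m-1}=(dD_m)^c$ for $m=n,\dots,1$. Then $D_m\le\lambda^C$ for all $m$. Moreover
\[ Td^{-1/m}\le T/\lambda\le\delta,\qquad \log T\le\log\delta+\log\lambda. \]
Each of the $n$ steps of the descent therefore multiplies the number of subvarieties by at most $\exp(Cf\delta\log\lambda)$. Hence $\log^+\#\Sigma\le Cf\delta\log\lambda$, which proves (2).

\subsection{Proof of (3)}
Now $F=K$ and $S$ are fixed. In the induction we may replace $U_1$ by the irreducible components of the Zariski closure of its $S$-integral points. We may thus assume that these points are dense in $U_1$, which is then geometrically integral. After enlarging $S$, the set $\cV(\cO_{K,S})$ is dense in $V$.

Let $V'\to V_{\bar K}$ be any connected finite \'etale cover. By the Chevalley--Weil theorem, all points of $V'$ above $\cV(\cO_{K,S})$ are defined over one number field, and they are dense in $V'$. By (L), the variety $V'$ admits no dominant rational map to a positive-dimensional variety of general type.

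Theorem \ref{thm:B} now shows that the image $M$ of $\pi_1^{\mathrm{top}}(V(\bbC))$ in $\pi_1(V_{\bar K})$ is linear. A positive-dimensional subvariety of $V^0_{\bar K}$ has infinite monodromy in $\pi_1(U_{\bar K})$, hence in $\pi_1(V_{\bar K})$. Its topological monodromy in $M$ is dense in the latter monodromy group, so it is infinite too.

By Lemma \ref{lem:linear}, property $(*)$ holds for some prime $\ell$. The argument of \S\ref{sec:two} then gives $\log^+\#\Sigma\le C\log(2+T)$. This completes the induction and the proof of the Main theorem. \qed

\small
\begin{thebibliography}{BFMS}

\bibitem[BB]{BB} Yu.~Bilu and A.~Borichev, \emph{Remarks on Eisenstein}, arXiv:1112.2290.

\bibitem[Bir]{Bir} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

\bibitem[BP]{BP} E.~Bombieri and J.~Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).

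\bibitem[BFMS]{BFMS} L.~Braun, S.~Filipazzi, J.~Moraga and R.~Svaldi, \emph{The Jordan property for local fundamental groups}, Geom. Topol. 26 (2022).

\bibitem[BM]{BM} Y.~Brunebarbe and M.~Maculan, \emph{Counting integral points of bounded height on varieties with large fundamental group}, J. reine angew. Math. 807 (2024). Numbering as in the 2022 preprint arXiv:2205.05436.

\bibitem[Cam]{Cam} F.~Campana, \emph{Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier 54 (2004).

\bibitem[Ch1]{Chiu1} K.~C.~T.~Chiu, \emph{Arithmetic sparsity in mixed Hodge settings}, arXiv:2206.11195.

\bibitem[Ch2]{Chiu2} K.~C.~T.~Chiu, \emph{Tower of coverings and polylog-size coverings of rational points}, arXiv:2610.06166.

\bibitem[DDMS]{DDMS} J.~Dixon, M.~du Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge, 1999.

\bibitem[ELS]{ELS} L.~Ein, R.~Lazarsfeld and K.~Smith, \emph{Uniform bounds and symbolic powers on smooth varieties}, Invent. Math. 144 (2001).

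\bibitem[ELV]{ELV} J.~Ellenberg, B.~Lawrence and A.~Venkatesh, \emph{Sparsity of integral points on moduli spaces of varieties}, Int. Math. Res. Not. (2023), 15073--15101.

\bibitem[GKP]{GKP} D.~Greb, S.~Kebekus and T.~Peternell, \emph{\'Etale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties}, Duke Math. J. 165 (2016).

\bibitem[HB]{HB} D.~R.~Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. 155 (2002).

\bibitem[Ko1]{Kol93} J.~Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. 113 (1993).

\bibitem[Ko2]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Lau]{Lau} M.~Laurent, \emph{Linear forms in two logarithms and interpolation determinants}, Acta Arith. 66 (1994).

\bibitem[LS]{LS} A.~Lubotzky and D.~Segal, \emph{Subgroup growth}, Birkh\"auser, 2003.

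\bibitem[Man]{Manin} \emph{Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces}, arXiv:2612.37749.

\bibitem[MS]{MS} A.~Mann and D.~Segal, \emph{Uniform finiteness conditions in residually finite groups}, Proc. London Math. Soc. 61 (1990).

\bibitem[McK]{McK} D.~McKinnon, \emph{Vojta's conjecture implies the Batyrev--Manin conjecture for K3 surfaces}, Bull. London Math. Soc. 43 (2011).

\bibitem[Mem]{Mem} S.~Memariansorkhabi, \emph{Sparsity of rational points on torsion level covers of Hilbert modular varieties}, arXiv:2609.30033.

\bibitem[NS]{NS} Y.~Namikawa and J.~Steenbrink, \emph{Global smoothing of Calabi--Yau threefolds}, Invent. Math. 122 (1995).

\bibitem[OAI]{OAI} OpenAI, collection of preprints, 2026, \url{github.com/openai/math}.

\bibitem[PS]{PS} Yu.~Prokhorov and C.~Shramov, \emph{Jordan property for Cremona groups}, Amer. J. Math. 138 (2016).

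\bibitem[Sch]{Sch} W.~M.~Schmidt, \emph{Number fields of given degree and bounded discriminant}, Ast\'erisque 228 (1995).

\bibitem[SGA1]{SGA1} A.~Grothendieck and M.~Raynaud, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Wal]{Wal} M.~Waldschmidt, \emph{Nombres transcendants et groupes alg\'ebriques}, Ast\'erisque 69--70 (1979).

\bibitem[Weh]{Weh} B.~A.~F.~Wehrfritz, \emph{Infinite linear groups}, Springer, 1973.

\end{thebibliography}

\end{document}
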